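\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\smin}{s_{\min}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bM}{\mathbf M}
\newcommand{\bR}{\mathbf R}
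\newcommand{\bK}{\mathbf K}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\fv}{\mathfrak v}
\newcommand{\T}{\mathsf T}
\newcommand{\dd}{\,\mathrm d}
\numberwithin{equation}{section}

\title[Bulk universality for non-Hermitian polynomials]{Bulk universality for non-Hermitian polynomials\\ in Wigner and iid matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine the local eigenvalue statistics of non-Hermitian polynomials of arbitrary degree in Wigner and iid matrices. Outside a real algebraic curve, at every point where the Brown measure has positive density, the rescaled eigenvalues converge to the Ginibre point process. The polynomial is assumed to be noncomposite and not isospectral to its transpose. The second condition is automatic for complex Wigner matrices, and for real or complex iid matrices without adjoints. The entries need moments of all orders. They may be discrete, and no moment matching is imposed.
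The proof adds no Gaussian component to the matrices. We establish an optimal operator-norm bound for overlaps of small singular vectors of a linearization. The randomness of a few rows then reduces the characteristic polynomial to the determinant of a perturbed Ginibre matrix, whose zeros we identify by unitary invariance.
\end{abstract}
\maketitle

\section{Introduction}

Let $P$ be a noncommutative polynomial and let $W=(W_1,\dots,W_n)$ be Wigner matrices of size $N$. The matrix $P(W)$ is in general nonnormal, and its eigenvalues can fill a region of the plane. Their global distribution was recently identified with a Brown measure: for Gaussian inputs in \cite{CGH,Han1,Collins}, and for entries with bounded densities in \cite{Han1,Han2}.

The global law does not describe the eigenvalues on the scale $N^{-1/2}$ of their spacing. For a single iid matrix, the local limit in the bulk is the Ginibre process \cite{MO,DY,Osman}. We prove that the same limit governs polynomials of every degree, whatever the entry laws.

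\subsection{Brown measure and notation}
Let $s_1,\dots,s_n$ be standard free semicircular variables with trace $\tau$. The Brown measure \cite{Brown} of $P(s)$ is
\[
 \mu_{P(s)}=\frac1{2\pi}\Delta U,\qquad U(z)=\tau(\log|P(s)-z|).
\]
A \emph{standard Gaussian matrix} has independent circular complex Gaussian entries of variance one. As its size grows, the eigenvalues of a square standard Gaussian matrix converge to the \emph{Ginibre process}, the determinantal process with kernel $\pi^{-1}\exp(z\bar w-|z|^2/2-|w|^2/2)$ \cite{Ginibre}. Point processes carry the vague topology.

We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ if also $Y\lesssim X$. An event is \emph{overwhelming} if its complement has probability $O(N^{-p})$ for every $p$. The relation $X\prec Y$ means that $|X|\le N^\varepsilon Y$ is overwhelming for each $\varepsilon>0$, uniformly in the deterministic parameters. For quantities with polynomially bounded moments, this is equivalent to the corresponding $L^p$ bounds. Such estimates can therefore be integrated over parameters. Cauchy's formula makes them simultaneous in a holomorphic parameter.

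\subsection{Wigner and iid matrices}
Fix $\iota_1,\dots,\iota_n\in\{1,i\}$. Let $\xi_{ab}\in\R^n$, $a\le b$, be independent centered random vectors such that
\begin{equation}\label{eq:model}
 \EE\,\xi_{ab}\xi_{ab}^\T=I_n\quad(a<b),\qquad
 \sup_{N,a,b}\EE\|\xi_{ab}\|^p<\infty\quad(p\ge1).
\end{equation}
Let $W_j$ be Hermitian, with $(W_j)_{ab}=N^{-1/2}\iota_j\xi_{ab,j}$ for $a<b$. Its diagonal entries are $N^{-1/2}\xi_{aa,j}$ if $\iota_j=1$, and zero otherwise. Thus $W_j^\T=\iota_j^2W_j$. It is standard that $\|W_j\|\lesssim1$ with overwhelming probability.

The coordinates of $\xi_{ab}$ may be dependent, so the model contains the usual ensembles. For $(\iota_1,\iota_2)=(1,i)$, a complex Wigner matrix with vanishing pseudovariance has the form $(W_1+W_2)/\sqrt2$, and a real iid matrix has the form $(W_1+iW_2)/\sqrt2$. A complex iid matrix is a linear combination of two uncorrelated real ones.

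\subsection{Local eigenvalue statistics}
Let $P\in\C\langle x_1,\dots,x_n\rangle$ be nonconstant. It is \emph{composite} if $P=h(Q)$ for a polynomial $Q$ and a one-variable polynomial $h$ of degree at least two. Define $P^\T$ by reversing each word and replacing $x_j$ with $\iota_j^2x_j$, so that $P^\T(W)=P(W)^\T$. Two polynomials are \emph{isospectral} if their values at every tuple of complex matrices have the same characteristic polynomial.

\begin{theorem}[Bulk universality]\label{thm:main}
Assume \eqref{eq:model}. Suppose that $P$ is noncomposite and is not isospectral to $P^\T$. There is a real algebraic curve $\Sigma\subset\C$, depending only on $P$ and $\iota$, outside which $\mu_{P(s)}$ has a continuous density $\rho$. For every $z\notin\Sigma$ with $\rho(z)>0$, the point process
\[
 \mathcal X_N^z=\sum_{a=1}^N\delta_{\sqrt{\pi\rho(z)N}\,(\lambda_a(P(W))-z)}
\]
converges in distribution to the Ginibre process.
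\end{theorem}

The point $z$ is fixed and is not averaged. The limits at different points are independent, apart from relations of an algebraic kind. For example, the spectrum of a real matrix is symmetric under conjugation.

\begin{theorem}[Independence]\label{thm:indep}
There is a symmetric relation on $\C\setminus\Sigma$, relating each point to finitely many points, with the following property. If $z_1,\dots,z_p$ are distinct, pairwise unrelated, and have $\rho(z_\alpha)>0$, then $\mathcal X_N^{z_1},\dots,\mathcal X_N^{z_p}$ converge jointly to independent Ginibre processes.
\end{theorem}

\begin{corollary}\label{cor:models}
Both theorems hold for every nonconstant noncomposite polynomial in independent matrices of the following kinds, with normalized entries having all moments:
\begin{enumerate}[label=(\alph*)]
\item complex Wigner matrices with vanishing pseudovariance;
\item complex iid matrices with vanishing pseudovariance, and their adjoints;
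\item real or complex iid matrices, without adjoints.
\end{enumerate}
\end{corollary}

For instance, the corollary covers $X_1X_2X_3+X_2^2+X_1$ for matrices $X_j$ with independent entries $\pm N^{-1/2}$.

\begin{remark}
If $P=h(Q)$, the eigenvalues of $P(W)$ are the images of those of $Q(W)$. The composite case is therefore described by applying the theorems to $Q$. Polynomials isospectral to their transposes include complex symmetric matrices, for which different statistics are expected \cite{HKKU}. We do not treat the spectral edge, or parts of the Brown measure carried by curves.
\end{remark}

\subsection{Main ideas of the proof}
Linearization replaces $P-z$ by a pencil $L-zJ$, where $J$ has rank one. The eigenvalues near $z$ are determined by the small singular values of this pencil and by the matrix of $J$ between the corresponding singular vectors. There are three steps.

First, we prove that on the singular vectors with singular values at most $\eta$, the matrix of $J$ has \emph{operator norm} $O(\eta^{1/2}N^\varepsilon)$, down to $\eta=N^{-1+\varepsilon}$. In the free model this follows from a factorization in Fock space. A local law valid for all Hermitian pencils transfers the bound to finite $N$ outside a subspace of dimension $N^\varepsilon$. An induction over scales removes that subspace.

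Second, we condition on all but $N^\delta$ rows and columns of $W$. Their projections on the small singular vectors of the remaining minor are nearly Gaussian, by the central limit theorem. This is the source of universality. It replaces the pencil by a Gaussian block matrix of size $4r$, with $r\asymp N^\delta$.

Third, we delete $q\approx r^{3/5}$ rows of this block matrix and restrict them to the kernel of the other rows. Since $q\gg r^{1/2}$, the kernel varies slowly with the local spectral parameter $\zeta$. Since $q\ll r^{2/3}$, the deleted rows are nearly centered on it. The characteristic polynomial becomes
\[
 (\text{a zero-free factor})\cdot\det(\Xi+E(\zeta)),
\]
up to a negligible error, where $\Xi$ is standard Gaussian and independent of $E(\zeta)$. By unitary invariance, the zeros depend asymptotically on $E$ only through one Hilbert--Schmidt norm. Jensen's formula identifies that norm with the Brown density.

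\subsection{Relation to previous work}
For one iid matrix, Tao and Vu \cite{TV15} proved local universality under four-moment matching. Maltsev and Osman \cite{MO} removed the matching in the complex bulk, and real entries were treated in \cite{DY,Osman}. These later proofs add a Gaussian component and use a partial Schur decomposition. That decomposition is not directly available for a linearization, many of whose blocks are deterministic. Local statistics are known for products of Ginibre matrices \cite{AB}, and for products of iid matrices under four-moment matching \cite{KOV}. For general non-Hermitian polynomials, the results known to us concern the global law and the spectrum \cite{Han1,Collins,Han2}.

Guionnet, Huang and Wang \cite{GHW} recently proved bulk universality for noncomposite \emph{self-adjoint} polynomials, using the local law of \cite{EKN} and a characterization of the sine process by loop equations. Theorem~\ref{thm:main} is the non-Hermitian counterpart. We take from \cite{GHW} the idea of deducing irreducibility from \cite{Volcic,HKV}. Irreducible coefficient families are also central in \cite{Han1,Han2}. The probabilistic argument here is different.

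Several other ingredients have precedents. Random characteristics were used for local laws in \cite{vSW}, and our normalization of the Dyson equation is related to that of \cite{AEK}. Fock space factorizations go back to \cite{Lehner}. Lemma~\ref{lem:twobody} is a standard argument for matrix product states \cite{FNW}. Optimal overlap bounds for Wigner and iid matrices were proved in \cite{CES,CEHS}. Reducing to a smaller Gaussian matrix by projecting a few rows is the method of \cite{TV10} for least singular values. Determinants of Gaussian analytic matrix functions were studied in \cite{Krishnapur}.

\subsection{Organization}
Section~\ref{sec:algebra} constructs the linearization and studies its Dyson equation. Section~\ref{sec:local} proves the local law, and Section~\ref{sec:overlap} the overlap bound. Sections~\ref{sec:gauss} and~\ref{sec:kernel} carry out the two reductions. Section~\ref{sec:zeros} identifies the zeros and proves the theorems.

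\section{Linearization and the Dyson equation}\label{sec:algebra}

We choose a linearization without invariant subspaces. We then show that its Dyson equation has a nondegenerate boundary value wherever the Brown density is positive, outside a curve.

\subsection{An irreducible linearization}
A pencil $L=A_0+\sum_jA_jx_j$ of size $m$ is \emph{irreducible} if $A_0$ is invertible and the tuple $(A_0^{-1}A_j)_j$ is nonzero and has no proper nonzero invariant subspace. By Burnside's theorem, the words in this tuple then span $M_m(\C)$. Two pencils are \emph{equivalent} if $L'=T_1LT_2$ with constant invertible $T_1,T_2$. Put
\[
 L^*=A_0^*+\sum_jA_j^*x_j,\qquad
 \bar L=\bar A_0+\sum_j\iota_j^2\bar A_jx_j,\qquad L^\T=\bar L^{\,*}.
\]
Then $\bar L(W)$ is the entrywise conjugate of $L(W)$. We call $L,L^*,\bar L,L^\T$ the four \emph{companions} of $L$.

\begin{lemma}\label{lem:lin}
Let $P$ be noncomposite. There are pencils $L_z=L-zJ$, with $J$ of rank one, and $c\ne0$, such that for all $N$ and $X\in M_N(\C)^n$,
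\begin{equation}\label{eq:lin}
 \det L_z(X)=c^N\det(P(X)-z),\qquad
 (\Tr\otimes\tau)\log|L_z(s)|=\log|c|+U(z).
\end{equation}
The pencil $L_z$ is irreducible for all but finitely many $z$. For each such $z$, only finitely many $w$ have a companion of $L_w$ equivalent to a companion of $L_z$. If $P$ is not isospectral to $P^\T$, the four companions of $L_z$ are pairwise inequivalent for $z$ outside a real algebraic curve.
\end{lemma}
\begin{proof}
For all but finitely many $z$, the polynomial $P-z$ is irreducible in the free algebra \cite{Volcic}. If also $z\ne P(0)$, then $\det(P(X)-z)$ is an irreducible polynomial in the entries of $X$ for all large $N$ \cite[Theorem~4.3]{HKV}. In particular it is nonconstant.

The word-chain pencil of \cite[Lemma~2.1]{Han2} satisfies \eqref{eq:lin}, since unipotent polynomial matrices reduce it to $\diag(P-z,I)$. Among the pencils satisfying \eqref{eq:lin}, choose one of minimal size $m$. No nonzero functional annihilates $J$ and all $A_j$, $j\ge1$. Otherwise constant row and column operations would produce a row $(1,0,\dots,0)$, which could be deleted together with the first column. Likewise, no nonzero vector is annihilated by $J$ and all $A_j$.

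Suppose that $A_je=0$ for all $j\ge1$, with $e\ne0$. Then $Je\ne0$ and $m\ge2$. Consider the square pencil $\ker J\to\C^m/\operatorname{Ran}J$ induced by $L$. Its determinant is proportional to the coefficient of $z^N$ in $\det L_z(X)$, so it is a nonzero constant. Its normalized coefficients are therefore jointly nilpotent and have a common left null vector. This gives a functional annihilating $J$ and all $A_j$, a contradiction. Thus the $A_j$ have no common kernel and, by symmetry, no common cokernel.

Each nonzero composition factor of the normalized tuple of $L_z$ contributes a nonconstant factor to $\det L_z(X)$ for large $N$. For all but finitely many $z$ there is consequently only one. A zero composition factor would then occur first or last, giving a common kernel or cokernel. Hence $L_z$ is irreducible.

Equivalent pencils are singular at the same tuples. Fix $X$ at which a companion of $L_z$ is singular. If this companion is equivalent to one of $L_w$, then $w$ or $\bar w$ is an eigenvalue of one of four matrices determined by $X$. This proves finiteness.

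The set of pairs $(z,w)$ for which $L_z$ is irreducible and equivalent to $(L_{\bar w})^*$ is constructible in $\C^2$ and has finite fibers. It lies in a complex algebraic curve, and setting $w=\bar z$ gives a real one. The same applies to $\bar L$. Finally, if $L_z$ is equivalent to $L_z^\T$ for infinitely many $z$, then $P$ and $P^\T$ are isospectral. The remaining pairs follow by symmetry.
\end{proof}

\subsection{Boundary values of the Dyson equation}
For Hermitian $B_1,\dots,B_n\in M_d(\C)$, put $\cS[X]=\sum_jB_jXB_j$. For $\im Z>0$, the matrix $M(Z)=(\mathrm{id}\otimes\tau)(\sum_jB_j\otimes s_j-Z)^{-1}$ is the unique solution of
\begin{equation}\label{eq:dyson}
 -M^{-1}=Z+\cS[M],\qquad\im M>0;
\end{equation}
see \cite{HT,HRS}. With $V=\im M$ and $V'=\im(-M^{-1})$, we have
\begin{equation}\label{eq:V}
 V'=\im Z+\cS[V],\qquad V=MV'M^*=M^*V'M.
\end{equation}
Let $f(Z)=(\Tr\otimes\tau)\log|\sum_jB_j\otimes s_j-Z|$. Then $\mathrm df=-\re\Tr(M\,\mathrm dZ)$. Integrating this with \eqref{eq:dyson} gives the known formula
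\begin{equation}\label{eq:f}
 f(Z)=-\log|\det M|+\tfrac12\re\Tr(M\cS[M]).
\end{equation}

The Hermitization of a pencil $L$ is
\[
 K=\begin{pmatrix}0&L\\L^*&0\end{pmatrix}=\sum_jB_jx_j-D,\qquad
 B_j=\begin{pmatrix}0&A_j\\A_j^*&0\end{pmatrix},\quad
 D=-\begin{pmatrix}0&A_0\\A_0^*&0\end{pmatrix}.
\]
We call the two summands of $\C^m\oplus\C^m$ the \emph{sectors}, and put $\sigma=\diag(I,-I)$. At $Z=D+i\eta$ we have $M^*=-\sigma M\sigma$. The matrices $V=\diag(V_1,V_2)$ and $V'=\diag(V_1',V_2')$ are block diagonal, and $\Tr V_1=\Tr V_2$. Write $\fv=\Tr V$.

\begin{lemma}\label{lem:bounded}
Let $L$ be irreducible. Uniformly over pencils near $L$ and $0<\eta\le1$, the matrices $M$ and $M^{-1}$ at $D+i\eta$ are bounded, and $V\asymp V'\asymp\fv I$.
\end{lemma}
\begin{proof}
By \eqref{eq:V}, $\Omega=V^{-1/2}MV'^{1/2}$ is unitary and $b_j=V'^{-1/2}B_jV^{1/2}$ is a contraction. Thus
\[
 V'^{-1/2}ZV^{1/2}=-\Omega^*-\sum_jb_j\Omega b_j
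\]
is bounded. Its off-diagonal blocks give $A_0V_2A_0^*\lesssim V_1'$ and $A_0^*V_1A_0\lesssim V_2'$.

Also $\Tr(M\cS[M])=\sum_j\Tr(\Omega b_j)^2$ is bounded, and $f$ is bounded above. By \eqref{eq:f}, $\det V/\det V'=|\det M|^2\gtrsim1$. Both inequalities can therefore be reversed. Since $A_jV_2A_j^*\le V_1'$, we obtain $AV_2A^*\lesssim V_2$ for $A=A_0^{-1}A_j$. The words in these matrices span $M_m(\C)$, so the same holds for every bounded $A$. Hence $V_2\asymp(\Tr V_2)I$, and similarly for $V_1$. The bounds on $M^{\pm1}$ follow from $M=V^{1/2}\Omega V'^{-1/2}$.
\end{proof}

A \emph{boundary value} of an irreducible $L$ is a limit $M$ of these solutions as $\eta\to0$ and the pencil tends to $L$. Passing to a subsequence, $V/\fv$ tends to some $\Lambda>0$. Then $\im M=\fv\Lambda$ with $\fv\ge0$, and \eqref{eq:V} gives $M\cS[\Lambda]M^*\le\Lambda$.

\begin{lemma}\label{lem:twobody}
Let $M,\widetilde M$ be boundary values of irreducible pencils $L,\widetilde L$. Suppose that $X\ne0$ and $X=\sum_jMB_jX\widetilde B_j\widetilde M^*$. There is a nonzero subspace $F$, invariant under all $\widetilde B_j\widetilde M^*$, on which $T=\Lambda^{-1}X$ is injective and
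\[
 T\widetilde B_j\widetilde M^*=B_jM^*T,\qquad
 T\widetilde B_j\widetilde D^{-1}=B_jD^{-1}T.
\]
Every subspace invariant under all $B_jM^*$ is invariant under all $B_jD^{-1}$.
\end{lemma}
\begin{proof}
Put $\omega_j=\Lambda^{-1/2}MB_j\Lambda^{1/2}$, so that $\sum_j\omega_j\omega_j^*\le I$, and define $\widetilde\omega_j$ likewise. The matrix $\widehat X=\Lambda^{-1/2}X\widetilde\Lambda^{-1/2}$ satisfies $\widehat X=\sum_j\omega_j\widehat X\widetilde\omega_j^*$. Normalize it to have norm one, and let $e$ be a unit vector in its top right singular space. Then
\[
 1=\sum_j\langle\omega_j^*\widehat Xe,\widehat X\widetilde\omega_j^*e\rangle.
\]
Equality in Cauchy--Schwarz shows that $\widetilde\omega_j^*e$ lies in the same singular space and that $\widehat X\widetilde\omega_j^*e=\omega_j^*\widehat Xe$. Undoing the conjugation gives $F$ and the first identity. The other assertions follow from $I+\sum_j(B_jM^*)^2=-DM^*$ and $B_jD^{-1}=B_jM^*(DM^*)^{-1}$.
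\end{proof}

The tuple $B_jD^{-1}=-\diag(A_jA_0^{-1},A_j^*A_0^{*-1})$ is the direct sum of tuples representing $L$ and $L^*$. If these are irreducible and inequivalent, its only proper nonzero invariant subspaces are the sectors. We call $L$ a \emph{bulk pencil} if it is irreducible, inequivalent to $L^*$, and has a boundary value with $\fv>0$.

\begin{lemma}\label{lem:bulk}
Let $L$ be a bulk pencil with such a boundary value $M$.
\begin{enumerate}[label=(\roman*)]
\item Every solution of $X=M\cS[X]M^*$ is a multiple of $\im M$.
\item Uniformly over pencils near $L$ and $0<\eta\le1$, we have $V\asymp\cS[V]\asymp I$ at $D+i\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The off-diagonal blocks of $B_jM^*$ are $-iA_jV_2$ and $-iA_j^*V_1$, so neither sector is invariant under all of them. By Lemma~\ref{lem:twobody}, the tuple $(B_jM^*)$ is irreducible. In (i), the same lemma shows that $\Lambda^{-1}X$ commutes with this tuple, so it is scalar.

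If $V\asymp I$ fails in (ii), there is a Hermitian boundary value $\widetilde M$ of $L$. Subtracting the Dyson equations, $X=M-\widetilde M\ne0$ satisfies $X=M\cS[X]\widetilde M^*$. By Lemma~\ref{lem:twobody}, the tuple $(B_j\widetilde M^*)$ is similar to the irreducible tuple $(B_jM^*)$. This is impossible, since $\widetilde M$ is off-diagonal and $B_j\widetilde M^*$ is block diagonal. Finally, $\sum_jB_j^2>0$ by irreducibility.
\end{proof}

\subsection{The exceptional curve}
\begin{proposition}\label{prop:curve}
Under the hypotheses of Theorem~\ref{thm:main}, there is a real algebraic curve $\Sigma$ outside which $U$ is $C^2$ and the companions of $L_z$ are irreducible and pairwise inequivalent. If $z\notin\Sigma$ and $\Delta U(z)>0$, then they are bulk pencils.
\end{proposition}
\begin{proof}
The solution for $L_z$ at $D+i\eta$ is semialgebraic in $(z,\eta)$. Where $L_z$ is irreducible it is locally bounded, so it has a semialgebraic limit $M(z)$ as $\eta\to0$. Let $\Sigma$ contain the exceptional points of Lemma~\ref{lem:lin}, the points near which $M(z)$ is not $C^1$, and the boundary of $\{\fv(z)>0\}$. These semialgebraic sets have empty interior, so they lie in a curve \cite{BCR}. By \eqref{eq:lin} and the formula for $\mathrm df$,
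\[
 \partial_zU=-\tfrac12\Tr(JM_{21}(z)),
\]
and $U$ is $C^2$ outside $\Sigma$.

Suppose that $z\notin\Sigma$ and $\fv(z)=0$. Then $\fv$ vanishes nearby, and the Dyson equation reads $M_{21}^{-1}=A_0-zJ-\sum_jA_jM_{21}A_j$. Let $X$ have lower-left block $\partial_{\bar z}M_{21}$ and all other blocks zero. Differentiation gives $X=M\cS[X]M^*$. If $X\ne0$, Lemma~\ref{lem:twobody} gives an intertwiner between the sectors, so $L_z$ is equivalent to $L_z^*$. Hence $X=0$ and $\Delta U(z)=0$.

Thus $\Delta U(z)>0$ makes $L_z$ a bulk pencil. The same holds for $L_z^*$ by exchanging sectors, and for $\bar L_z$, whose solution is $M^\T$.
\end{proof}

\section{A local law for arbitrary Hermitian pencils}\label{sec:local}

We shall apply a local law to auxiliary pencils with very unequal coefficients. We therefore prove one that needs no stability assumption. Let
\[
 H=\sum_jB_j\otimes W_j,\qquad g(Z)=N^{-1}\langle(H-Z)^{-1}\rangle,
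\]
where $\langle\cdot\rangle$ is the unnormalized partial trace onto $M_d(\C)$ and $d$ is fixed. Let $H_l$ be the minor on the first $l$ spatial indices.

We use one standard large deviation bound. Let $x_j$ be the block of $W_j$ in the first $l$ rows and the next $k$ columns. For $A$ independent of these blocks,
\begin{equation}\label{eq:quad}
 \bigl\|x_i^*Ax_j-\delta_{ij}N^{-1}(\Tr A)I_k\bigr\|
 \prec N^{-1}\bigl(\sqrt k\,\|A\|_{\HS}+k\|A\|\bigr).
\end{equation}
Indeed, truncate the entries at $N^\varepsilon$. For a fixed unit vector $e\in\C^k$, the rows of $(x_1e,\dots,x_ne)$ are independent and subgaussian. Apply the Hanson--Wright argument \cite{RV} and take a union over a net of size $C^k$.

\subsection{The resolvent}
\begin{theorem}\label{thm:local}
Fix $\varepsilon>0$ and put $\kappa=N^{-1+\varepsilon}$. Uniformly over all Hermitian $B_j$ and all $Z$ with $Y=\im Z>0$ and $\im M(Z)\ge\kappa Y^{-1}$,
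\[
 \|Y^{1/2}(g(Z)-M(Z))Y^{1/2}\|\prec N^{-1}.
\]
\end{theorem}
\begin{proof}
\emph{Normalization.} Multiplying $H-Z$ by $V^{1/2}$ on both sides, we may assume $V=I$. Then $Y\ge\kappa$ and
\[
 V'=(M^*M)^{-1}=(MM^*)^{-1}=Y+\sum_jB_j^2\le I.
\]
Set
\[
 Y_k=Y+\Bigl(1-\frac kN\Bigr)\sum_jB_j^2,\qquad
 a_k=\min\Bigl\{\frac N{N-k},\frac1\kappa\Bigr\},\qquad\alpha_k=\frac{a_k}N,
\]
and $\|X\|_k=\|Y_k^{1/2}XY_k^{1/2}\|$. These norms decrease in $k$. The matrices $B_j$, $Y_k$, $B_jM$, $MB_j$, $Y_k^{1/2}M$ and $MY_k^{1/2}$ are contractions. Moreover,
\begin{equation}\label{eq:ak}
 \|Y_k^{-1/2}B_j\|^2\le a_k,\qquad\alpha_k\le N^{-\varepsilon},\qquad
 \sum_{k<N}\alpha_k\lesssim\log N.
\end{equation}

\emph{A random characteristic.} Starting from $Z_0=-M^{-1}$, define
\[
 g_k=N^{-1}\langle(H_k-Z_k)^{-1}\rangle,\qquad
 M_k=-(Z_k+\cS[g_k])^{-1},\qquad Z_{k+1}=Z_k-N^{-1}\cS[M_k].
\]
Write $N(g_{k+1}-g_k)=M_k+\nu_k$ and $\delta_k=N^{-1}\sum_{i<k}\nu_i$. Then $M_k^{-1}=M^{-1}-\cS[\delta_k]$. Stop at the first $k$ for which $\|\delta_k\|_k>N^{-1+\varepsilon/2}$.

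Before stopping, $\|\delta_k\|\le N^{-\varepsilon/2}$. Hence $M_k$ satisfies the preceding contraction bounds up to a constant. The identity $M_k-M=M\cS[\delta_k]M_k$ gives
\begin{equation}\label{eq:Mk}
 \|M_k-M\|\lesssim N^{-\varepsilon/2},\qquad
 \|\cS[M_k-M]\|+\|M_k-M\|_k\lesssim a_k\|\delta_k\|_k.
\end{equation}
By \eqref{eq:ak}, $Z_k$ is within $o(\kappa)$ of $-M^{-1}-(k/N)\cS[M]$, whose imaginary part is $Y_k$. Therefore $\im Z_k\asymp\im Z_{k+1}\asymp Y_k$. Also $\im g_k\lesssim I$, since $g_k=\delta_k+N^{-1}\sum_{i<k}M_i$.

Put $G=(H_k-Z_k)^{-1}$, $\widetilde G=(H_k-Z_{k+1})^{-1}$ and $S=\cS[M_k]$. We have $\widetilde G-G=-N^{-1}\widetilde GSG$ and $\|G\|\lesssim1/\kappa$. Thus $\widetilde G$ differs from $G$ by a factor $I+o(1)$ on either side. The Ward identity gives, for both matrices and their adjoints,
\begin{equation}\label{eq:ward}
 \|Y_k^{1/2}GY_k^{1/2}\|\lesssim1,\qquad
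 \|Y_k^{1/2}G\|_{\HS}^2\lesssim N,\qquad
 \|B_jG\|_{\HS}^2\lesssim a_kN.
\end{equation}

\emph{One step.} Let $x$ be the new block column of $H_{k+1}$ and $h$ its new diagonal block. Let $\EE'$ denote expectation over them. The new corner of the resolvent is $\Gamma=(h-Z_{k+1}-x^*\widetilde Gx)^{-1}$, and
\[
 \cE:=\Gamma^{-1}-M_k^{-1}
 =h-(1-\EE')x^*\widetilde Gx+N^{-1}S-N^{-1}\cS[\langle\widetilde G-G\rangle].
\]
Every term is a sum of matrices ending in some $B_j$. By \eqref{eq:quad} and \eqref{eq:ward},
\[
 \|\cE M_k\|\prec\alpha_k^{1/2},\qquad\|\EE'\cE M_k\|\lesssim\alpha_k.
\]
Hence $\Gamma-M_k=M_kT_0$, where $T_0=-\cE M_k+O_\prec(\alpha_k)$. Define the random linear map
\[
 \Psi(T)=Y_k^{1/2}\bigl(M_kT+\langle\widetilde GxM_kTx^*\widetilde G\rangle\bigr)Y_k^{1/2}.
\]
By \eqref{eq:ward}, $\|\EE'\Psi\|\lesssim1$. The random entries of $\Psi$ are quadratic forms in the new column. Their matrices are products of blocks of $B_j\widetilde GY_k^{1/2}$ and $Y_k^{1/2}\widetilde GB_iM_k$, so they have Hilbert--Schmidt norm $O(\sqrt{a_kN})$. Thus $\|\Psi-\EE'\Psi\|\prec\alpha_k^{1/2}$.

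Block inversion gives
\[
 N(g_{k+1}-g_k)=\langle\widetilde G-G\rangle+\Gamma+\langle\widetilde Gx\Gamma x^*\widetilde G\rangle.
\]
Since $\EE'xM_kx^*=N^{-1}S\otimes I$, it follows that
\[
 Y_k^{1/2}\nu_kY_k^{1/2}=\Psi(T_0)+(\Psi-\EE'\Psi)(I)
 -N^{-2}Y_k^{1/2}\langle\widetilde GS\widetilde GSG\rangle Y_k^{1/2}.
\]
The last term is $O(\alpha_k)$, because $\|S\widetilde GS\|\lesssim a_k$. Also $\Psi(T_0)=-(\EE'\Psi)(\cE M_k)+O_\prec(\alpha_k)$. Before stopping, $\nu_k$ is bounded by a power of $N$. We conclude that
\[
 \|\nu_k\|_k\prec\alpha_k^{1/2},\qquad\|\EE'\nu_k\|_k\prec\alpha_k.
\]

\emph{Conclusion.} Burkholder's inequality, \eqref{eq:ak} and monotonicity of the norms give $\|\delta_k\|_k\prec N^{-1}$ for the stopped process. With overwhelming probability it therefore does not stop. Summing \eqref{eq:Mk} yields $\|g_N-M\|_N+\|Z_N-Z\|\prec N^{-1}$. Finally, the resolvent identity and \eqref{eq:ward} give $\|g(Z)-g_N\|_N\lesssim\|Z_N-Z\|$.
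\end{proof}

\subsection{Determinants and inertia}
\begin{corollary}\label{cor:det}
Let $D$ be Hermitian, with $\|B_j\|,\|D\|\le N^C$.
\begin{enumerate}[label=(\roman*)]
\item For $N^{-C}\le\eta\le N^C$, we have $\log|\det(H-D-i\eta)|-Nf(D+i\eta)\prec1$.
\item Suppose that $\sum_jB_j\otimes s_j-D$ has no spectrum in $[-N^{-C},N^{-C}]$. Let $t_-$ be the value of $\Tr\otimes\tau$ on its negative spectral projection. Then $H-D$ has $Nt_-+O_\prec(1)$ nonpositive eigenvalues.
\end{enumerate}
\end{corollary}
\begin{proof}
Minimize $f(D+iY)-\kappa\log\det Y$ over $Y\ge\eta I$. Since $f(D+iY)\ge\log\det Y$, there is a minimizer of polynomially bounded norm. The first-order conditions at this minimizer give
\[
 V\ge\kappa Y^{-1},\qquad\Tr V(Y-\eta)\le\kappa d.
\]
We use the following fact: if $h$ is holomorphic with $\im h\ge0$ on the upper half-plane, then $\lambda\im h(i\lambda)$ is nondecreasing in $\lambda>0$.

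It shows first that Theorem~\ref{thm:local} applies at $D+i\lambda Y$ for all $\lambda\ge1$. Integrate that estimate from $\lambda=1$ to a large power of $N$, where both logarithmic determinants equal $N\log\det(\lambda Y)+o(1)$. This proves the estimate in (i) at $D+iY$.

Next apply the fact to $h(w)=\Tr[(Y-\eta)g(D+i\eta+w(Y-\eta))]$. The derivative of $N^{-1}\log|\det|$ along the segment from $D+i\eta$ to $D+iY$ is $\im h(i\lambda)$, $0\le\lambda\le1$. It is polynomially bounded and at most $\im h(i)/\lambda\prec\kappa/\lambda$. Its integral is thus $O_\prec(\kappa)$, and the same holds for $f$. Since $\varepsilon$ is arbitrary, (i) follows.

For (ii), let $\Phi(w)$ be the difference between $\log\det(H-D-w)$ and its free counterpart, normalized to vanish at $i\infty$. By (i), $\re\Phi\prec1$ in any polynomial range of $w$. The interior gradient estimate gives $\Phi'(iy)\prec1/y$, and hence $\Phi(iy)\prec1$. Take $y=N^{-C-2}$. Comparing (i) at $Ny$ and $2Ny$ shows that only $O_\prec(1)$ eigenvalues lie in $[-Ny,Ny]$. Each other eigenvalue contributes $0$ or $-\pi$ to the argument of the determinant, up to $O(1/N)$. The bound on $\im\Phi(iy)$ now proves (ii).
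\end{proof}

\section{Overlaps of small singular vectors}\label{sec:overlap}

Fix bulk pencils $L^1,\dots,L^p$ such that they and their adjoints are pairwise inequivalent. Let $K$ be the direct sum of their Hermitizations; it has $2p$ sectors. Let $M$ be the direct sum of their boundary values, and $V=\im M>0$. A matrix $B$ is \emph{regular} if $\Tr(BQVQ)=0$ for each sector projection $Q$. In particular, a matrix mapping one sector to a different one is regular. Write
\[
 K_l=H_l-D,\qquad G_l(\eta)=(K_l-i\eta)^{-1},\qquad
 |G_l(\eta)|=(K_l^2+\eta^2)^{-1/2}.
\]
Throughout, $(1-c_0)N\le l\le N$ for a small constant $c_0$.

\begin{theorem}\label{thm:overlap}
Let $B$ be a fixed regular matrix. For $N^{-1+\varepsilon}\le\eta\le1$ and $N-l\lesssim N\eta$,
\[
 \bigl\||G_l(\eta)|^{1/2}B|G_l(\eta)|^{1/2}\bigr\|\prec\eta^{-1/2}.
\]
\end{theorem}

The trivial bound is $\eta^{-1}$. We may assume that $B$ is Hermitian.

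Let $M_t$ denote the solution of \eqref{eq:dyson} with $t\cS$ in place of $\cS$. By Lemmas~\ref{lem:bounded} and~\ref{lem:bulk}, $M_t(D+i\eta)$ and its inverse are bounded for $t$ near one, and its imaginary part is comparable to $I$. Theorem~\ref{thm:local}, applied in size $l=tN$, gives
\begin{equation}\label{eq:minor}
 N^{-1}\langle G_l(\eta)\rangle=tM_t(D+i\eta)+O_\prec((N\eta)^{-1}),\qquad
 N^{-1+\varepsilon}\le\eta\le1.
\end{equation}
The usual dyadic counting argument then shows that the increasingly ordered singular values of each $L^\alpha$, evaluated on the minor, satisfy
\begin{equation}\label{eq:count}
 s_i\asymp i/N\qquad(i\ge N^\varepsilon)
\end{equation}
with overwhelming probability. In particular, $N^{-1}\Tr|G_l(\eta)|\prec1$.

\subsection{The free inequality}
\begin{lemma}\label{lem:free}
For $0<\eta\lesssim1$, we have $\pm B\le C(\eta^{1/2}+\eta^{-3/2}K(s)^2)$.
\end{lemma}
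\begin{proof}
Represent $s_j=\ell_j+\ell_j^*$ on the full Fock space, where $\ell_i^*\ell_j=\delta_{ij}$. Put $\mathfrak a=\sum_jB_j\otimes\ell_j$. Since $\mathfrak a^*X\mathfrak a=\cS[X]$, the Dyson equation gives
\[
 K(s)=(I+\mathfrak a^*M)(M^{-1}+\mathfrak a).
\]
Here $V'=\cS[V]>0$, and by \eqref{eq:V}, $M^*\mathfrak a$ is an isometry for the inner product $\langle\cdot,V'\cdot\rangle$. For a vector $u$, set $y=V'^{-1}(M^{-1}+\mathfrak a)u$. Then
\[
 \|V'^{1/2}(I+M^*\mathfrak a)y\|^2=2\re\langle y,K(s)u\rangle
 \lesssim\|u\|\,\|K(s)u\|.
\]
The same holds for $y'=V'^{-1}(M^{*-1}+\mathfrak a)u$, with $M$ and $M^*$ exchanged. Moreover, $y'-y=2iu$.

Let $\Gr(y,y')$ be the matrix of Fock inner products between the coordinates of $y$ and $y'$, so that $\langle y',By\rangle=\Tr(B\Gr(y,y'))$. Each of the four Gram matrices formed from $y,y'$ is a fixed point of one of the maps $X\mapsto M^{(*)}\cS[X]M^{(*)}$, up to an error $O(\|u\|^{3/2}\|K(s)u\|^{1/2})$. By finite dimensionality, it lies within a comparable distance of an exact fixed point.

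The exact fixed points are linear combinations of the matrices $QVQ$. For $M\cS[\cdot]M^*$, the diagonal blocks are covered by Lemma~\ref{lem:bulk}. The blocks between different pencils vanish by Lemma~\ref{lem:twobody} and inequivalence. The other three maps reduce to this one through $M^*=-\sigma M\sigma$. Since $B$ is regular,
\[
 |\langle u,Bu\rangle|\lesssim\|u\|^{3/2}\|K(s)u\|^{1/2}.
\]
Young's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:few}
Under the hypotheses of Theorem~\ref{thm:overlap}, the matrix $|G_l(\eta)|^{1/2}B|G_l(\eta)|^{1/2}$ has $O_\prec(1)$ eigenvalues of modulus greater than $C\eta^{-1/2}\log N$.
\end{lemma}
\begin{proof}
The free model of $K_l$ differs from $K(s)$ by $O(\eta)$ in norm. It therefore satisfies Lemma~\ref{lem:free} at each scale $\eta_j=2^j\eta\lesssim1$. Apply Corollary~\ref{cor:det}(ii), in size $l$, to
\[
 \begin{pmatrix}\theta\pm B&\lambda K_l\\\lambda K_l&-I\end{pmatrix},\qquad
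 \theta=2C\eta_j^{1/2},\quad\lambda^2=C\eta_j^{-3/2}.
\]
Its Schur complement is $\theta\pm B+\lambda^2K_l^2$, whose free counterpart is at least $\theta/2$. Thus there is a subspace $F_j$ of codimension $O_\prec(1)$ on which
\[
 |\langle u,Bu\rangle|\le\theta\|u\|^2+\lambda^2\|K_lu\|^2.
\]
Decompose $u=|G_l(\eta)|^{1/2}\xi=\sum_iu_i$ according to the dyadic scale $\eta_i$ of $|K_l|+\eta$. The conditions $u_i\in F_j$ for all $i\le j$ define a subspace of codimension $O_\prec(1)$. On it, polarization gives
\[
 |\langle u_i,Bu_j\rangle|\lesssim\eta_j^{1/2}\|u_i\|\|u_j\|
 \lesssim\eta^{-1/2}\|\xi_i\|\|\xi_j\|\qquad(i\le j).
\]
Sum over $i,j$ and use the min--max principle.
\end{proof}

\subsection{Adding rows and columns}
Vectors on a minor are extended by zero. We use the elementary bound
\begin{equation}\label{eq:abs}
 |G_l(\eta)|\lesssim I+\int_\eta^1\im G_l(y)\frac{\dd y}y.
\end{equation}

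\begin{lemma}\label{lem:add}
Let $l'=l-k$ and $\eta'=k/N$. Fix $\gamma>0$.
\begin{enumerate}[label=(\roman*)]
\item If $w$ depends only on $H_{l'}$, then for $N^{-1+\varepsilon}\le\eta\le1$,
\[
 \langle w,|G_l(\eta)|w\rangle\prec\langle w,|G_{l'}(\eta')|w\rangle.
\]
\item For $N^\gamma\eta'\le y\le1$, the block of $G_l(y)$ on the last $k$ indices has norm $O_\prec(1)$. The corresponding block of $|G_l(y)|$ also has norm $O_\prec(1)$, and its block on the first $l'$ indices is $\prec|G_{l'}(\eta')|$ as a quadratic form.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Fix $y\in[\eta,1]$. In this part, write $M=M_{l/N}(D+iy)$ and
\[
 Z_j=D+iy+N^{-1}(l-j)\cS[M],\qquad y_j=y+(l-j)/N.
\]
Then $\im Z_j\asymp y_jI$ and $M_{j/N}(Z_j)=M$. Let $\phi_j=\langle w,(H_j-Z_j)^{-1}w\rangle$. With the one-step notation from the proof of Theorem~\ref{thm:local},
\[
 \phi_{j+1}-\phi_j=\langle w,\widetilde Gx\Gamma x^*\widetilde Gw\rangle
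 -N^{-1}\langle w,\widetilde G\cS[M]Gw\rangle.
\]
Theorem~\ref{thm:local} and \eqref{eq:quad} give $\Gamma=M+O_\prec((Ny_j)^{-1/2})$. The Ward identity gives $\|\widetilde Gw\|^2+\|\widetilde G^*w\|^2\lesssim\im\phi_j/y_j$. The increment is therefore a martingale difference of size $O_\prec(\im\phi_j/(Ny_j))$, plus an error $O_\prec(\im\phi_j/(Ny_j)^{3/2})$.

Stop when $\im\phi_j$ first exceeds $2\im\phi_{l'}$. Summing gives a total change $O_\prec((Ny)^{-1/2}\im\phi_{l'})$, so with overwhelming probability there is no stopping. Since $\|Z_{l'}-D\|\lesssim y+\eta'$, the resolvent identity gives
\[
 \im\phi_{l'}\lesssim\langle w,\im G_{l'}(y+\eta')w\rangle
 \le\langle w,|G_{l'}(\eta')|w\rangle.
\]
Now use \eqref{eq:abs}.

(ii) Let $X$ be the block joining the old and new indices, and $G'=G_{l'}(y)$. By \eqref{eq:quad} and \eqref{eq:minor}, the inverse of the lower-right block $\Gamma$ of $G_l(y)$ equals
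\[
 M_{l'/N}(D+iy)^{-1}\otimes I_k+O_\prec(N^{-\gamma/2}).
\]
Thus $\|\Gamma\|\prec1$. Likewise $\||G'|^{1/2}X\|\prec1$. The upper-left block $G'+G'X\Gamma X^*G'$ is consequently $\prec|G'|\le|G_{l'}(\eta')|$ as a form. Apply \eqref{eq:abs} again.
\end{proof}

\subsection{Removing the exceptional directions}
\begin{proof}[Proof of Theorem~\ref{thm:overlap}]
Denote the norm in the theorem by $\mathcal N(l,\eta)$, and fix $\gamma>0$. If $\eta\ge N^{-3\gamma}$, it is $O(N^{3\gamma})$. Otherwise put $k=\lceil N^{1+\gamma}\eta\rceil$, $l'=l-k$, $\eta'=k/N$, $G=G_l(\eta)$ and $G'=G_{l'}(\eta')$. Note that $N-l'\lesssim N\eta'$.

Let $u=|G|^{1/2}\xi$ with $\|\xi\|=1$, and let $u',u''$ be its parts on the old and new indices. Since $|G|\lesssim N^{2\gamma}|G_l(N^\gamma\eta')|$, Lemma~\ref{lem:add}(ii) gives, uniformly in $\xi$,
\[
 \||G'|^{-1/2}u'\|^2+\|u''\|^2\prec N^{2\gamma}.
\]
Diagonalize $|G'|^{1/2}B|G'|^{1/2}$. By Lemma~\ref{lem:few}, all but $O_\prec(1)$ of its eigenvalues are $O_\prec(\eta'^{-1/2})$. Let $e$ be a unit eigenvector for an exceptional eigenvalue. It depends only on $H_{l'}$, so Lemma~\ref{lem:add}(i), with $w=|G'|^{-1/2}e$, gives
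\[
 |\langle e,|G'|^{-1/2}u'\rangle|^2\le\langle w,|G|w\rangle\prec1.
\]
Since $\langle u,Bu\rangle=\langle u',Bu'\rangle+\langle u'',Bu''\rangle$, we obtain
\[
 \mathcal N(l,\eta)\prec N^{2\gamma}\eta^{-1/2}+\mathcal N(l',\eta').
\]
After at most $1/\gamma$ iterations, $\mathcal N(l,\eta)\prec N^{3\gamma}\eta^{-1/2}$. Since $\gamma$ is arbitrary, the theorem follows.
\end{proof}

\section{Reduction to a Gaussian block matrix}\label{sec:gauss}

Call $z,w\notin\Sigma$ \emph{related} if some companion of $L_z$ is equivalent to a companion of $L_w$. By Lemma~\ref{lem:lin}, each point is related to finitely many points. Fix pairwise unrelated $z_1,\dots,z_p$ with $\rho(z_\alpha)>0$. By Proposition~\ref{prop:curve}, Section~\ref{sec:overlap} applies to the family consisting of all $L_{z_\alpha}$ and $\bar L_{z_\alpha}$.

We describe the construction at one point $z=z_\alpha$. Put
\[
 k=\lfloor N^{1/10000}\rfloor,\qquad r=mk,\qquad q=\lfloor r^{3/5}\rfloor,\qquad
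 R=r^{1/25},\qquad L(\zeta)=L_{z+\zeta/\sqrt N}(W).
\]
From now on, $\prec$ requires only probability tending to one. Estimates are uniform for $|\zeta|\le2R$. An \emph{admissible factor} is a holomorphic matrix function on this disk whose norm and inverse norm are at most $N^C$.

\begin{proposition}\label{prop:gauss}
On an extension of the probability space, there are standard Gaussian matrices $\sa$ and $\sbb$, of sizes $r\times3r$ and $3r\times r$, and a holomorphic matrix function $\bM$ of size $4r$, with the following properties. The Gaussian matrices for all the points $z_\alpha$ are independent of each other and of all the functions $\bM$. Set
\[
 \bE(\zeta)=\bM(\zeta)+\frac1{\sqrt r}\begin{pmatrix}0&\sbb\\\sa&0\end{pmatrix}.
\]
With probability tending to one:
\begin{enumerate}[label=(\roman*)]
\item Up to admissible factors on both sides, $L(\zeta)$ equals $\diag(\bE(\zeta)+O(r^{-19}),I)$, with a holomorphic error.
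\item $\bM(0)=\diag(\Theta,\mathbf C)$, where $\|\mathbf C\|\prec1$ and $\Theta$ is a nonnegative increasing diagonal matrix of size $3r$, with $\Theta_i\asymp i/r$ for $i\ge q$.
\item $\|\bM(\zeta)-\bM(0)\|\prec|\zeta|r^{-1/2}$.
\item $\bE(0)$ has at least $3q$ singular values of size $O_\prec(q/r)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Scaling.} Let $L'$ be the minor of $L(0)$ on the first $N-k$ indices, with singular value decomposition $L'v_i=s_iu_i$. Put $\omega_i=\max(i/3,r)/N$. By \eqref{eq:count}, $\omega_i\asymp s_i+r/N$. Write $L(\zeta)$ in the singular bases of $L'$, and multiply the $i$th row and the $i$th column by $\omega_i^{-1/2}$. We obtain
\[
 \begin{pmatrix}\Theta+\cT(\zeta)&\mathbf b\\\mathbf a&L''(\zeta)\end{pmatrix},\qquad
 \Theta_i=\frac{s_i}{\omega_i},\qquad
 \cT_{ij}(\zeta)=-\frac{\zeta\langle u_i,Jv_j\rangle}{\sqrt{N\omega_i\omega_j}},
\]
where $L''$ has size $r$. The perturbation $J$ maps one sector to the other, so Theorem~\ref{thm:overlap} at $\eta=r/N$ gives $\|\cT(\zeta)\|\prec|\zeta|r^{-1/2}$. By \eqref{eq:quad}, $\|\mathbf a\|,\|\mathbf b\|\prec1$. Also $\Theta_i\asymp1$ for $i\ge r$.

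Apply \eqref{eq:count} to the full matrix $L(0)$. It has $3q$ singular values $O(q/N)$. Since $\omega_i\ge r/N$, the scaled matrix has $3q$ singular values $O(q/r)$. All eliminations below use factors whose norms and inverse norms are $O_\prec(1)$. They therefore preserve this property, which will give (iv).

\emph{Eliminating the large singular values.} Let $n_0=r^{50}$. Denote the indices $i\le n_0$ by $\mathrm w$ and the others by $\mathrm f$. We take the Schur complement of $(\Theta+\cT)_{\mathrm{ff}}$, whose inverse $\mathcal Z(\zeta)$ is bounded. Theorem~\ref{thm:overlap} at $\eta=n_0/N$ gives
\[
 \|\cT_{\mathrm{ff}}\|\prec|\zeta|n_0^{-1/2},\qquad
 \|\cT_{\mathrm{fw}}\|_{\HS}^2+\|\cT_{\mathrm{wf}}\|_{\HS}^2
 \prec\frac{|\zeta|^2}N\sum_{i\le n_0}\omega_i^{-1}\prec|\zeta|^2.
\]
The correction to the upper-left block depends only on the minor. It vanishes at $\zeta=0$ and has norm $O_\prec(|\zeta|^2/r)$.

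If $Y$ depends only on the minor, then \eqref{eq:quad} gives $\|\mathbf a_{\mathrm f}Y\|_{\HS}\prec(k/n_0)^{1/2}\|Y\|_{\HS}$, and similarly for $\mathbf b_{\mathrm f}$. The corrections to the off-diagonal blocks are therefore $O_\prec(R\sqrt{k/n_0})$.

The correction to the lower-right block is a quadratic form in the last $k$ columns. Its matrix is $\omega_{\mathrm f}^{-1/2}\mathcal Z(\zeta)\omega_{\mathrm f}^{-1/2}$. This has Hilbert--Schmidt norm $O(N/\sqrt{n_0})$ and trace norm $O(N\log N)$. Its difference from its value at zero has trace norm $O_\prec(NRn_0^{-1/2})$. By \eqref{eq:quad}, the new lower-right block is
\[
 c\otimes I_k+O_\prec((k+R)n_0^{-1/2}),
\]
where $c$ depends only on the minor and $\|c\|\prec1$. All these errors are at most $r^{-20}$.

\emph{Gaussian approximation.} Condition on the minor. The entries of $\mathbf b_{\mathrm w}$ and $\mathbf a_{\mathrm w}$, multiplied by $\sqrt{N\omega_i}$, are
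\[
 \beta_i(\mu,b)=\sum_{a\le N-k}\sum_j\iota_j\xi_{ab,j}\,u_i(a)^*A_je_\mu,\qquad
 \beta_i'(\mu,b)=\sum_{a\le N-k}\sum_j\bar\iota_j\xi_{ab,j}\,e_\mu^*A_jv_i(a).
\]
Here $i\le n_0$, $\mu\le m$, $b>N-k$, and $u_i(a),v_i(a)\in\C^m$ are spatial components. Different values of $b$ give independent variables.

Consider all these variables and their conjugates, for all the points $z_\alpha$. Every covariance has the form $\langle w,Bw'\rangle$, where $B$ is a fixed matrix and $w,w'$ are among the vectors $u_i,v_i,\bar u_i,\bar v_i$. The conjugate vectors are singular vectors of the minor of $\bar L_z(W)$. The four types of vector, for the different points, belong to distinct sectors.

By Theorem~\ref{thm:overlap}, a covariance between distinct sectors is $O_\prec(\sqrt{n_0/N})$. Within a sector, subtract a multiple of the identity from $B$ to make it regular. With the same error we obtain
\[
 \EE\,\beta_i(\mu,b)\overline{\beta_{i'}(\mu',b)}
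 =\delta_{ii'}\,\frac{e_{\mu'}^*\bigl(\sum_jA_j^*V_1A_j\bigr)e_\mu}{\Tr V_1},
\]
and the analogous formula for $\beta'$ with $\sum_jA_jV_2A_j^*$. Both matrices are positive definite. Multiply the last $r$ columns and rows by fixed invertible matrices to make these covariances the identity.

Lemma~\ref{lem:add}(ii) with $k=1$, after relabeling the indices, bounds every diagonal block of $G_{N-k}(N^{-1/2})$. Hence
\[
 \sum_{i\le n_0}\bigl(\|u_i(a)\|^2+\|v_i(a)\|^2\bigr)\prec N^{-1/2}\qquad(a\le N-k).
\]
The whole array is thus a sum of independent centered vectors in dimension $d_0\lesssim rn_0$, whose third absolute moments sum to $m_3\prec rn_0N^{-1/4}$.

Yurinskii's theorem \cite[Chapter~10]{Pollard} couples such a sum with a Gaussian vector of the same covariance. The distance exceeds $3t$ with probability $O(b_0(1+|\log b_0|))$, where $b_0=d_0m_3t^{-3}$. Take $t=N^{-1/20}$. Since $rn_0\le N^{1/100}$, this probability tends to zero. Correcting the covariance costs $o(t)$. We may therefore replace the arrays $\beta,\beta'$ by standard Gaussian arrays, independent of each other and of the minor, at a cost less than $r^{-20}$.

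\emph{The remaining block.} Finally, eliminate the indices $3r<i\le n_0$. Their diagonal block again has a bounded inverse. The corrections depend only on the minor and on the Gaussian variables with $i>3r$. At $\zeta=0$ they affect only the lower-right block, and their variation in $\zeta$ is $O_\prec(|\zeta|r^{-1/2})$. For $i\le3r$ we have $N\omega_i=r$, which gives the stated form of $\bE$. Property (ii) follows from \eqref{eq:count}.
\end{proof}

\section{From the block matrix to a Ginibre matrix}\label{sec:kernel}

Let $\bR(\zeta)$ be $\bE(\zeta)$ with its first $q$ rows deleted, and put $\bR=\bR(0)$. Let $\bE'$ be the square matrix obtained by deleting also the first $q$ columns of $\bR$. We write vectors as $(x,y)$, where the \emph{bottom part} $y\in\C^r$ consists of the last $r$ coordinates and $x$ is the \emph{top part}. We use repeatedly that a standard Gaussian $a\times b$ matrix with $a\ge2b$ has all singular values comparable to $\sqrt a$, with probability $1-O(e^{-ca})$.

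\subsection{The kernel of the retained rows}
\begin{lemma}\label{lem:kernel}
The following bounds hold, uniformly over the indicated vectors.
\begin{enumerate}[label=(\roman*)]
\item If $w=(x,y)$ is a unit vector with $\|\bR w\|\le r^{-1/10}$ or $\|\bE'^*w\|\le r^{-1/10}$, then $1\prec\|x\|$ and $1\prec\|y\|$.
\item $\bR$ has full row rank, and its pseudoinverse satisfies $\|\bR^+\|\prec r/q$.
\item If $w=(x,y)\in\ker\bR$, then $\|(x_1,\dots,x_q)\|\prec\sqrt{q/r}\,\|w\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Consider $\bR$. The retained rows of $\sbb$ form a tall Gaussian matrix, so the top equations give $\|y\|\lesssim\|x\|+r^{-1/10}$. For $i>r/10$ we have $\Theta_i\gtrsim1$. These equations therefore also bound the part of $x$ with $i>r/10$ by $C(\|y\|+r^{-1/10})$. The first $\lfloor r/10\rfloor$ columns of $\sa$ form another tall Gaussian matrix. The bottom equations then give $\|x\|\prec\|y\|+r^{-1/10}$. The proof for $\bE'^*$ is the same, with $\sa$ and $\sbb$ exchanged.

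(ii) Given $\bM$, the determinant of $\bE'$ is a nonzero polynomial in the Gaussian entries. Thus $\bR$ has full row rank almost surely. Fix $\varepsilon>0$, and let $\mathcal G$ be the event that $\bR$ has full row rank and $\|y\|\ge N^{-\varepsilon}\|w\|$ on $\ker\bR$.

Let $e$ be a fixed unit vector supported on the top rows. Let $F_e$ be the common kernel of the rows $h^*\bR$ with $h\perp e$. Then $\|\bR^+e\|^{-1}$ is the norm of the restriction of $e^*\bR$ to $F_e$. Given $\bM$ and $F_e$, the row $e^*\bR$ is a fixed vector plus $r^{-1/2}$ times a standard Gaussian vector acting on the bottom part.

Since $\ker\bR\subset F_e$, on $\mathcal G$ the map $F_e\ni w\mapsto y$ has at least $q$ singular values not smaller than $N^{-\varepsilon}$. This last property depends only on $F_e$. By Anderson's inequality for shifted Gaussian vectors, for $j=\lfloor q/2\rfloor$,
\[
 \EE\,\mathbf 1_{\mathcal G}\|\bR^+e\|^{2j}
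 \le(rN^{2\varepsilon})^j\frac{(q-j-1)!}{(q-1)!}
 \le(CrN^{2\varepsilon}/q)^j.
\]
Now replace $e$ by an independent standard Gaussian vector on the top rows. Its squared norm has $j$th moment at most $(Cr)^j$. On the other hand, averaging $\|\bR^+e\|^{2j}$ over this vector gives at least $j!\,\|\bR^+Q_{\rm top}\|^{2j}$, where $Q_{\rm top}$ projects on the top rows. Markov's inequality yields $\|\bR^+Q_{\rm top}\|\prec r/q$.

If $\|\bR^+\|>r^{1/10}$, then (i) applies to the left singular vector for the least singular value of $\bR$. Hence $\|\bR^+\|\prec\|\bR^+Q_{\rm top}\|$, which proves (ii).

(iii) Write $w=(x',w')$, where $x'$ consists of the first $q$ coordinates. Let $\sa_1$ be the first $q$ columns of $\sa$. The kernel equation is
\[
 \bE'w'=-r^{-1/2}(0,\sa_1x').
\]
By Proposition~\ref{prop:gauss}(iv) and interlacing, $\bE'$ has $2q$ singular values $O_\prec(q/r)$. Let $\Pi$ project on the left singular vectors for its $2q$ smallest singular values. It is independent of $\sa_1$. By (i), its restriction to the bottom coordinates has $2q$ singular values whose reciprocals are $O_\prec(1)$. The Gaussian bound therefore gives
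\[
 \sqrt{q/r}\,\|x'\|\prec r^{-1/2}\|\Pi(0,\sa_1x')\|
 =\|\Pi\bE'w'\|\prec(q/r)\|w\|.\qedhere
\]
\end{proof}

\subsection{Restriction of the deleted rows}
\begin{proposition}\label{prop:ginibre}
There are a standard Gaussian $q\times q$ matrix $\Xi$ and a holomorphic $q\times q$ matrix function $E$ with the following properties. The matrices $\Xi$ for the points $z_\alpha$ are independent of each other and of all the functions $E$. With probability tending to one, $L(\zeta)$ equals
\[
 \diag\bigl(\Xi+E(\zeta)+O(r^{-15}),\,I\bigr)
\]
up to admissible factors, with a holomorphic error. Moreover,
\begin{equation}\label{eq:E}
 \|E(0)\|\prec r^{-1/10},\qquad
 \|E(\zeta)-E(0)\|\prec|\zeta|\sqrt q\,r^{-1/10}.
\end{equation}
\end{proposition}
\begin{proof}
Choose a $4r\times q$ matrix $\bK_0$ whose columns span $\ker\bR$ and whose bottom part $Y_0$ is an isometry. By Lemma~\ref{lem:kernel}(i), $\|\bK_0\|\prec1$. Put
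\[
 \mathcal Z(\zeta)=\bigl(I+\bR^+(\bR(\zeta)-\bR)\bigr)^{-1}.
\]
Proposition~\ref{prop:gauss}(iii) and Lemma~\ref{lem:kernel}(ii) give
\[
 \|\mathcal Z(\zeta)-I\|\prec(r/q)|\zeta|r^{-1/2}\asymp|\zeta|r^{-1/10}.
\]
Since $\bR(\zeta)\mathcal Z(\zeta)=\bR$, the columns of $\mathcal Z(\zeta)\bK_0$ span $\ker\bR(\zeta)$. Multiply on the right by a holomorphic matrix close to $I$ to obtain a basis $\bK(\zeta)$ with bottom part $Y_0+Y_1(\zeta)$, where
\[
 Y_0^*Y_1(\zeta)=0,\qquad\|\bK(\zeta)-\bK_0\|\prec|\zeta|r^{-1/10}.
\]

Let $\sbb_1$ and $\bM_1$ be the first $q$ rows of $\sbb$ and $\bM$. The deleted rows of $\sqrt r\,\bE(\zeta)$, applied to $\bK(\zeta)$, give $\Xi+E(\zeta)$ with
\[
 \Xi=\sbb_1Y_0,\qquad E(\zeta)=\sbb_1Y_1(\zeta)+\sqrt r\,\bM_1(\zeta)\bK(\zeta).
\]
The matrix $\sbb_1$ is independent of $\bM$ and $\bR(\cdot)$. Since $Y_0^*Y_1=0$, the matrix $\Xi$ is standard Gaussian and independent of $E$. The same reasoning gives joint independence for the different points.

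Multiplying $\bE(\zeta)$ on the right by $(\bK(\zeta),\mathcal Z(\zeta)\bR^+)$ makes it block triangular, with diagonal blocks $r^{-1/2}(\Xi+E(\zeta))$ and $I$. The multiplier and its inverse have norm $O_\prec(r^{2/5})$. Including the error from Proposition~\ref{prop:gauss}(i) and taking a Schur complement proves the factorization.

At zero, $E(0)$ is $\sqrt r\diag(\Theta_1,\dots,\Theta_q)$ times the first $q$ rows of $\bK_0$. By Lemma~\ref{lem:kernel}(iii),
\[
 \|E(0)\|\prec\sqrt r\,(q/r)\sqrt{q/r}\asymp r^{-1/10}.
\]
Since $Y_1$ has $q$ columns, $\|\sbb_1Y_1(\zeta)\|\prec\sqrt q\,|\zeta|r^{-1/10}$. The variation of $\sqrt r\,\bM_1\bK$ is $O_\prec(|\zeta|)$, because $\|\bM_1(0)\|\lesssim q/r$. This proves \eqref{eq:E}.
\end{proof}

\section{Zeros of perturbed Ginibre determinants}\label{sec:zeros}

Let $\Xi$ be a standard Gaussian $q\times q$ matrix. We need two facts about its perturbations. The first will identify the intensity of the zeros, and the second their law. Bounding the distance of each row from the span of the others gives, for every deterministic $E$,
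\begin{equation}\label{eq:lsv}
 \PP\{\smin(\Xi+E)\le t\}\le q^2t^2.
\end{equation}

\subsection{The logarithmic determinant}
\begin{lemma}\label{lem:logdet}
Let $\|E\|^2\le\theta q$ with $\theta\le1/2$, and put $b=\|E\|_{\HS}^2/q$. Then
\[
 \EE\bigl|\log|\det(\Xi+E)|^2-\log q!-b\bigr|\lesssim\theta b+\log q.
\]
\end{lemma}
\begin{proof}
Let $\mathsf e_j$ denote the elementary symmetric functions. Expansion in minors and the arithmetic--geometric mean inequality give
\[
 \EE|\det(\Xi+E)|^2=\sum_j(q-j)!\,\mathsf e_j(E^*E)
 =\int_0^\infty e^{-t}\det(t+E^*E)\dd t
 \le\int_0^\infty e^{-t}(t+b)^q\dd t\le e^bq!.
\]
The positive part of the quantity in the lemma thus has expectation at most one. It remains to bound its mean from below.

Write the inverse determinant as a Gaussian integral over $\C^q$ and use polar coordinates. With $u=t/(1+t)$ and $w$ uniform on the unit sphere,
\[
 \EE\det(|\Xi+E|^2+\eta^2)^{-1}
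 =\frac1{(q-1)!}\int_0^\infty u^qe^{-\eta^2t}\,\EE e^{-u\|Ew\|^2}\frac{\dd t}t.
\]
By Jensen's inequality in the radius of a Gaussian vector,
\[
 \EE e^{-u\|Ew\|^2}\le\det(I+uE^*E/q)^{-1}\le e^{-ub'},\qquad b'=(1-\theta)b.
\]
Since $b'\le q-1$, we have $u^qe^{-ub'}\le u^{q-b'}e^{-b'}\le ue^{-b'}$. For $\eta=q^{-3}$, the integral is therefore $O(e^{-b'}\log q)$. Another application of Jensen's inequality gives
\[
 \EE\log\det(|\Xi+E|^2+\eta^2)\ge\log q!+b'-C\log q.
\]
By \eqref{eq:lsv}, removing $\eta$ changes the left side by $O(q^2\eta)$.
\end{proof}

\subsection{Convergence of the zeros}
\begin{lemma}\label{lem:zeros}
Let $E_q$ be deterministic holomorphic $q\times q$ matrix functions on disks exhausting $\C$. Suppose there are matrices $F_q$ such that
\[
 q^{-1}\|F_q\|_{\HS}^2\to1,\qquad q^{-1}\|F_q\|^2\to0,\qquad
 q^{-1}\|E_q(\zeta)-\zeta F_q\|_{\HS}^2\to0
\]
locally uniformly in $\zeta$. Then the functions $\varphi_q(\zeta)=\det(\Xi+E_q(\zeta))/\det\Xi$ are tight for locally uniform convergence. Every limit in law equals one at zero, and its zeros form the Ginibre process.
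\end{lemma}
\begin{proof}
Write $\Xi=U_1\diag(s_i)U_2^*$, with increasing $s_i$ and independent Haar unitaries $U_1,U_2$. Put $t_i=(\sqrt q\,s_i)^{-1}$, and $t_i=0$ for $i>q$.

We first bound the $t_i$. The variable $t_1$ is tight \cite{Edelman}. Deleting $i$ rows of $\Xi$ leaves a matrix whose inverse squared singular values have expected sum $(q-i)/i$. Interlacing gives $\EE t_{2i}^2\le i^{-2}$. A union over dyadic $i$ shows that $t_*=\sup_ii^{3/4}t_i$ is tight. On $\{t_*\le T\}$,
\begin{equation}\label{eq:esym}
 \mathsf e_j((t_i^2)_i)\le\inf_{x>0}x^{-j}\prod_i(1+xT^2i^{-3/2})\le C_T^{\,j}j^{-3j/2}.
\end{equation}

Let $\mathcal Y(\zeta)=\sqrt q\,U_1^*E_q(\zeta)U_2$. Expanding in principal minors,
\[
 \varphi_q(\zeta)=\sum_{I\subset[q]}\Bigl(\prod_{i\in I}t_i\Bigr)\det\mathcal Y_{II}(\zeta).
\]
Given $(t_i)$, the terms are orthogonal, by invariance of $U_2$ under changes of column phases. For $|I|=j$ and bounded $\zeta$, unitary invariance gives
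\[
 \EE|\det\mathcal Y_{II}|^2=q^j\binom qj^{-2}\mathsf e_j(E_q^*E_q)\le C^jj!.
\]
By \eqref{eq:esym}, on $\{t_*\le T\}$ the terms with $I\not\subset[h]$ have total second moment at most
\[
 \Bigl(\sum_{i>h}t_i^2\Bigr)\sum_{j\ge1}C^jj!\,\mathsf e_{j-1}((t_i^2)_i)\lesssim h^{-1/2}.
\]
By Cauchy's formula, $\varphi_q$ is therefore approximated locally uniformly, in probability and uniformly in $q$, by its restriction to $I\subset[h]$.

Fix $h$. The first $h$ columns of $F_qU_2$ have Gram matrix tending to the identity in probability. Its mean tends to $I$, and the variances of its entries are $O(\|F_q\|^2\|F_q\|_{\HS}^2/q^2)$. Applying the independent matrix $\sqrt q\,U_1^*$ gives Gaussian limits. The contribution of $E_q(\zeta)-\zeta F_q$ to each entry of $\mathcal Y$ tends to zero in $L^2$. Hence $\mathcal Y_{[h][h]}(\zeta)$ converges to $\zeta$ times a standard Gaussian matrix, independent of $(t_i)$.

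Along any subsequence on which $(t_i)$ converges in law, $\varphi_q$ thus converges to an entire function equal to one at zero. The law of this limit does not depend on the choice of $E_q$. The choice $E_q(\zeta)=-\zeta I$ satisfies the hypotheses, and its zeros are the eigenvalues of $\Xi$. Hurwitz's theorem shows that the zeros of the limit form the Ginibre process.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:indep}]
Use the notation of Proposition~\ref{prop:ginibre}.

\emph{Removing the error.} Fix a circle $|\zeta|=\varrho\le R$, possibly depending on $N$. By \eqref{eq:E} and Cauchy's formula, $E$ is $r$-Lipschitz on it. Apply \eqref{eq:lsv} with $t=r^{-4}$ on a net of mesh $r^{-6}$. With probability tending to one, $\smin(\Xi+E(\zeta))\ge r^{-5}$ on the circle and at zero. At these points,
\begin{equation}\label{eq:final}
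 \det L(\zeta)=\chi(\zeta)\det(\Xi+E(\zeta))(1+O(r^{-1})),\qquad
 \smin(L(\zeta))\ge N^{-C},
\end{equation}
where $\chi$ is holomorphic and has no zeros on $|\zeta|\le2R$.

\emph{Identifying the intensity.} Take $\varrho\in\{r^{1/100},R\}$. For a function $\psi$, let $\mathcal A\psi$ be its average on the circle minus $\psi(0)$. By \eqref{eq:final}, regularizing the Hermitization of $L(\zeta)$ at $\eta=N^{-C-2}$ changes $\log|\det L(\zeta)|^2$ by $o(1)$. The corresponding change in $Nf$ is also $o(1)$, by Lemma~\ref{lem:bounded}. Corollary~\ref{cor:det}(i) and \eqref{eq:lin} therefore give
\[
 \mathcal A\log|\det L|^2=2N\mathcal A\bigl[U(z+\zeta/\sqrt N)\bigr]+O_\prec(1)
 =(\pi\rho(z)+o(1))\varrho^2.
\]
Here we used that $U$ is $C^2$ near $z$, with $\Delta U=2\pi\rho$.

Write $E(\zeta)=\sum_{j\ge0}E^{(j)}\zeta^j$ and $b_j=\|E^{(j)}\|_{\HS}^2/q$. By \eqref{eq:E}, $b_0\to0$ in probability and $\|E(\zeta)\|^2\le r^{-1/10}q$ for $|\zeta|\le R$. Apply Lemma~\ref{lem:logdet} conditionally on $E$, and average over the circle. Since $\mathcal A\log|\chi|=0$, Parseval's identity and \eqref{eq:final} give
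\[
 \sum_{j\ge1}b_j\varrho^{2j}=(\pi\rho(z)+o(1))\varrho^2
\]
in probability, for both radii. The estimate at $R$ gives $b_j\lesssim R^{2-2j}$. At $\varrho=r^{1/100}$, the terms with $j\ge2$ consequently sum to $O(\varrho^4/R^2)=o(1)$. Therefore, in probability,
\[
 q^{-1}\|E^{(1)}\|_{\HS}^2\to\pi\rho(z),\qquad
 q^{-1}\|E(\zeta)-\zeta E^{(1)}\|_{\HS}^2\to0
\]
locally uniformly. Also $q^{-1}\|E^{(1)}\|^2\to0$ by \eqref{eq:E}.

\emph{The limit.} Pass to a subsequence on which these limits hold almost surely, and condition on $E$. Lemma~\ref{lem:zeros} applies in the variable $\sqrt{\pi\rho(z)}\,\zeta$. By \eqref{eq:final} on fixed circles and the maximum principle,
\[
 \frac{\det L(\zeta)}{\chi(\zeta)\det\Xi}-\frac{\det(\Xi+E(\zeta))}{\det\Xi}\longrightarrow0
\]
locally uniformly in probability. By \eqref{eq:lin}, the zeros of the first function are the points $\sqrt N(\lambda_a(P(W))-z)$. Hurwitz's theorem proves Theorem~\ref{thm:main}.

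For several unrelated points, condition on all the functions $E$. The matrices $\Xi$ remain independent, and each conditional limit is the Ginibre process. This proves Theorem~\ref{thm:indep}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:models}]
Express the inputs in the model \eqref{eq:model}. Noncompositeness is unchanged by an invertible linear change of variables and by adding unused variables. In each of the three cases, such a change makes $P$ and $P^\T$ depend on disjoint sets of variables. If they were isospectral, $\det(P(X)-z)$ would be independent of $X$. This contradicts the first paragraph of the proof of Lemma~\ref{lem:lin}.
\end{proof}

\end{document}
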